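# Mochizuki's Formula for the Moduli Stacks of Semistable Sheaves, in Integral K-Theory and in Chow Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective surface with $p_g>0$. We study the index of perfect complexes on the moduli stack of semistable sheaves of any positive rank on $X$. It takes values in the integral $K$-group of any smooth projective parameter variety. We prove that it does not depend on the polarization, and we express it through Seiberg–Witten invariants and Hilbert schemes of points. The formula has no condition involving the polarization or $H^1(X,\mathcal O_X)$, and strictly semistable sheaves are allowed. A Riemann–Roch theorem identifies the index with Mochizuki's invariants. It follows that these invariants satisfy integrality properties, and that the strong form of Mochizuki's formula holds in every rank modulo rational equivalence.

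## 1 Introduction

### 1.1 Problems

Throughout, $X$ is a smooth connected complex projective surface with canonical bundle $K$ and $p_g>0$. Fix an ample line bundle $H=\mathcal O(1)$ and a Chern character $y$ of rank $r>0$. We write $P_y$ for its reduced Hilbert polynomial.

Mochizuki [Mo] uses Bradlow pairs to attach rational numbers $\int_{\mathcal M^{ss}(\hat y)}\Phi$ to the stack of semistable sheaves. For $p_g>0$ he proves two theorems about them [Mo, §7.5]. They do not depend on a generic $H$. If $H^1(X,\mathcal O)=0$, $P_y>P_K$ and $\chi(y)$ is large enough, they are sums of integrals over products of Hilbert schemes, weighted by Seiberg–Witten invariants. The range of this sum is cut out by inequalities depending on $H$. We consider three problems.

* **(A)** Define the invariants on the moduli stack itself, without denominators.
* **(B)** The numbers are obtained from algebraic cycles on $\operatorname{Pic}\times X^m$ by passing to cohomology. When $p_g>0$, the cycle class map has a very large kernel. Prove the two theorems for the cycles.
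* **(C)** Remove the hypothesis $P_y>P_K$ and the inequalities. In rank two this is the *strong form* of the formula, conjectured in [GNY].

We solve all three in every rank.

### 1.2 The index

Let $\mathfrak M(y)$ be the derived stack of torsion-free sheaves of type $y$, with universal sheaf $E$. It has a *reduced* version $\mathfrak M(y)^\circ$, with the same classical truncation and with obstruction spaces $\operatorname{Ext}^2(E,E)_0$ (§2.3). The scalar automorphisms of $E$ decompose each complex on these stacks by *weight*.

Let $B$ be a smooth projective variety. For a complex $G$ on $B\times\mathfrak Y$ whose direct image on $B$ is perfect, let $\chi_B(\mathfrak Y,G)\in K_0(B)$ be the class of that direct image. For any perfect complex $F$ on $B\times\mathfrak M(y)$, define
$$\operatorname{Ind}_H(y;F):=\chi_B\bigl(\mathfrak M^{ss}_H(y)^\circ,F\bigr)\in K_0(B).$$
Only the weight zero part of $F$ contributes. We do not assume that $F$ is tautological.

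### 1.3 Reduction to Hilbert schemes

Fix a line bundle $L$ on $X$. With $R\mathrm{Hom}$ taken along $X$, put
$$V(E)=R\mathrm{Hom}(L,E),\qquad N(E_1,E_2)=V(E_2)\oplus R\mathrm{Hom}(E_1,E_2)[1]\oplus R\mathrm{Hom}(E_2,E_1)[1].$$
Write $e(N)=\Lambda_{-1}N^\vee$, and let $z$ be the standard character of $\mathbb G_m$. The symbol $\operatorname{Res}_z$ means the constant term of the expansion at $z=\infty$ minus that of the expansion at $z=0$ (§2.1).

In §3.4 we fix finitely many effective divisors $D$ and integers $m_D$, depending only on $X$, which represent the virtual structure sheaves of the Hilbert schemes of divisors. They satisfy $\chi(\mathcal O(D))=\chi(\mathcal O_X)$. The sum of the $m_D$ in a given class is its Seiberg–Witten invariant [DKO, CK]. Let $\mathcal I$ be the universal ideal sheaf on $X^{[n]}\times X$, and let $\Xi_D=\mathcal O(D)^{[n]}$ be the tautological bundle.

**Theorem 1.1.** *Let $r\ge2$. For all $H,y,L,B$ and $F$,*
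$$\operatorname{Ind}_H\Bigl(y;\operatorname{Res}_z\frac{F(Ez)}{e(V(Ez))}\Bigr)=-\sum_{D,n}m_D\,\chi_B\Bigl(X^{[n]}\times\mathfrak M_H^{ss}(y_2)^\circ,\ \operatorname{Res}_z\frac{F(E_1\oplus E_2z)\,e(\Xi_D)}{e(N(E_1,E_2z))}\Bigr).\tag{1}$$
*Here $E_1=\mathcal I\otimes L(D)$, and $E_2$ is the universal sheaf of the complementary type $y_2$. The sum is finite.*

To iterate (1), consider the tuples $(D_1,\dots,D_{r-1};n_1,\dots,n_r)$ for which $\bigoplus E_i$ has type $y$, where
$$E_i=\mathcal I_i\otimes L(D_i)\quad(i<r),\qquad E_r=\mathcal I_r\otimes\mathcal P$$
on $Y\times X$, with $Y=\operatorname{Pic}^{a}\times\prod_iX^{[n_i]}$. The class $a$ is determined by $y$ and the $D_i$, and $\mathcal P$ is the Poincaré bundle normalized at a point $x_0\in X$. There are finitely many such tuples. The sums in (3) and (4) run over all of them.

**Theorem 1.2.**

1. *The class $\operatorname{Ind}_H(y;F)\in K_0(B)$ is the same for all ample $H$.*
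2. *Suppose that $r\geq 2$, that $F$ has weight zero, and that*
$$\chi(L,y)>(r-2)\chi(\mathcal O_X).\tag{2}$$
*Put $w_i=z_1\cdots z_{i-1}$. Then*
$$\operatorname{Ind}_H(y;F)=(-1)^{r-1}\sum\ \prod_{i<r}m_{D_i}\cdot\chi_B\Bigl(Y,\ \operatorname{Res}_{z_{r-1}}\cdots\operatorname{Res}_{z_1}\frac{F(\bigoplus E_iw_i)\prod_{i<r}e(\Xi_{D_i})}{\prod_{i<j}e(N(E_i,E_jw_j/w_i))}\Bigr).\tag{3}$$

For any $y$, condition (2) holds with $L=\mathcal O(-m)$ and $m\gg0$.

### 1.4 Invariants in Chow groups

Chow groups have rational coefficients. A *descendent over $B$* is a linear combination of expressions
$$\Phi(E)=\int_{X^k}\gamma\cdot\operatorname{ch}_{l_1}(E^{(1)})\cdots\operatorname{ch}_{l_k}(E^{(k)}),\qquad \gamma\in CH^*(B\times\operatorname{Pic}^{c_1(y)}\times X^k).$$
Here $E^{(i)}$ is pulled back from the $i$-th copy of $X$, and $\gamma$ is pulled back by the determinant. Put
$$\omega=c_1(E|_{x_0})/r,\qquad \hat E=Ee^{-\omega},\qquad \mathbb T=-R\mathrm{Hom}(E,E).$$
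Mochizuki's construction, recalled in §5.1, gives a cycle $\int_{\mathcal M^{ss}(\hat y)}\Phi(\hat E)\in CH^*(B)$. His numbers are recovered by taking $B=\operatorname{Pic}^{c_1(y)}\times X^k$ and pairing with cohomology classes.

**Theorem 1.3.** *If $F$ has weight zero, then*
$$\operatorname{ch}\operatorname{Ind}_H(y;F)=r\int_{\mathcal M^{ss}(\hat y)}\operatorname{ch}(F)\operatorname{td}(\mathbb T)\quad\text{in }CH^*(B).$$

**Theorem 1.4.** *The cycle $\int_{\mathcal M^{ss}(\hat y)}\Phi(\hat E)$ is the same for all ample $H$. Suppose that $r\ge2$ and that (2) holds. Put $t_r=0$, $T_i=\sum_{j<i}t_j/(r-j)-t_i$ and $\chi_i=\sum_{j\ge i}\chi(L,E_j)$. Then this cycle equals*
$$(-1)^{r-1}\sum\ \prod_{i<r}m_{D_i}\int_Y\operatorname{Res}_{t_{r-1}}\cdots\operatorname{Res}_{t_1}\frac{\Phi(\bigoplus E_ie^{T_i})\prod_{i<r}t_i^{\chi_i-1}\operatorname{Eu}(\Xi_{D_i})}{\prod_{i<j}\operatorname{Eu}(N(E_i,E_je^{T_j-T_i}))}\tag{4}$$
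*in $CH^*(B)$. Here $\operatorname{Eu}$ is the equivariant Euler class, and $\operatorname{Res}_t$ takes the coefficient of $t^{-1}$ in the expansion in $t^{-1}$.*

For $L=\mathcal O$, the summands of (4) are those of [Mo, §7.5.2]. If $P_y>P_K$, they all satisfy Mochizuki's inequalities, because the classes $K-D_i$ are effective. Thus Theorem 1.4 contains his formula.

Let $d=1+p_g-\chi(y,y)$ be the expected dimension.

**Corollary 1.5.**

1. *Let $F_1,\dots,F_s$ be perfect complexes of weight zero and constant rank on $\mathfrak M(y)$, and let $\sum k_i=d$. Then $r\int_{\mathcal M^{ss}(\hat y)}\prod c_{k_i}(F_i)$ is an integer. This applies to all virtual Chern numbers, with or without strictly semistable sheaves.*
2. *Suppose that the classical stack of $H$-semistable sheaves has dimension $d-1$, as it does for large discriminant [HL2, Ch. 9]. Let $\lambda$ be a line bundle on $\mathfrak M(y)$ which descends to the Gieseker moduli scheme $M_H(y)$. Then the ordinary Euler characteristic $\chi(M_H(y),\lambda)$ equals $\operatorname{Ind}_H(y;\lambda)$, so Theorems 1.2 and 1.3 compute it.*

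Let $R^*(X^k)\subset CH^*(X^k)$ be generated by the diagonals and by the pull-backs of $c_2(X)$ and of divisors on $X$.

**Corollary 1.6.** *For any point $\mathcal L\in\operatorname{Pic}^{c_1(y)}$,*
$$\int_{\mathcal M^{ss}(\hat y)}{\det}^*[\mathcal L]\cdot\prod_{i=1}^k\operatorname{ch}_{l_i}(\hat E^{(i)})\ \in R^*(X^k).$$

For example, suppose that all semistable sheaves of type $y$ and determinant $\mathcal L$ are stable and have $\operatorname{Ext}^1(E,E)_0=\operatorname{Ext}^2(E,E)_0=0$. Then the sum of their classes $c_2(E)\in CH_0(X)$ is a combination of $c_2(X)$ and products of divisors. For K3 surfaces, this special case is due to Huybrechts and Voisin (see [V]).

### 1.5 Some remarks

**Remark 1.7.** Joyce [J, §7.7] treats arbitrary polarizations and irregular surfaces in rational homology. Kool, Manschot and Thomas [KMT] prove the strong form for numerical invariants in rank two, for any $b_1$, when there are no strictly semistable sheaves. They name higher rank, strictly semistable sheaves and $K$-theory as further problems.

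The idea of using maps $E\to K$ together with sections of $E$ is taken from [KMT]. They relate the two through a $(-2)$-shifted symplectic structure. We use an elementary duality for local cohomology (Proposition 2.3).

**Remark 1.8.** In place of master spaces we use non-abelian localization, due to Teleman and Woodward [TW] and, for derived stacks, to Halpern-Leistner [H1, H2, H3]. Karpov and Moreira [KM] have used it for $K$-theoretic invariants of semistable objects and their wall-crossing. The reduced derived structure follows [STV]. The vanishing of the contributions from pairs of rank greater than one is the derived form of [Mo, §6.2]. The cycles in Problem (B) are introduced in [Mo, §7.1].

**Remark 1.9.** Let $X$ be a K3 surface, $L=\mathcal O$ and $F=\mathcal O$, and let $y$ be the type of a rigid stable bundle of rank two. The index is $1$.

* If the determinant $\mathcal L$ has $\mathcal L^2=-2$, then $\chi(y)=2$. Only $D_1=0$, $n_1=0$, $n_2=1$ contributes, and (3) reads $1=\chi(\mathcal O_X)-\chi(\mathcal L^{-1})$, whatever the sign of $\mathcal L\cdot H$.
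* If $\mathcal L^2=-10$, then $\chi(y)=0$. By (1), the right side of (3) is the index of $1-\det V$, which is $0$. So (2) is sharp in rank two.

Theorem 1.3 needs $p_g>0$: on $\mathbb P^2$, the type of $\mathcal O^{\oplus2}$ has $d=-3$ and $\operatorname{Ind}(\mathcal O)=1$. We do not treat the case $p_g=0$, or parabolic structures.

### 1.6 Outline of the paper

Section 2 contains three general facts on indices. Section 3 describes the stacks of pairs. In Section 4 we prove Theorems 1.1 and 1.2. In Section 5 we pass to Chow groups.

## 2 Preliminary

### 2.1 Notation

Call a derived stack *complete* if it is quasi-smooth and of finite type, and its classical truncation has a projective good moduli space. Its structure sheaf then has bounded coherent cohomology, so $\chi_B$ is defined for every perfect complex.

For a perfect complex $V$, put $\varepsilon(V)=\det V[-\operatorname{rk}V]$. If $N=N_+\oplus N_-$ is split into positive and negative weights, the two expansions of $1/e(N)$ are
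$$\langle N\rangle_\infty=\operatorname{Sym}(N_+^\vee\oplus N_-)\otimes\varepsilon(N_-),\qquad\langle N\rangle_0=\operatorname{Sym}(N_-^\vee\oplus N_+)\otimes\varepsilon(N_+).$$
Each weight component is perfect. By definition, $\operatorname{Res}_zG/e(N)$ is the weight zero part of $G\otimes\langle N\rangle_\infty$ minus that of $G\otimes\langle N\rangle_0$.

Symmetric powers of an extension have finite filtrations. Hence, in computing indices, we may replace $N$ by the direct sum of the pieces of a finite filtration.

### 2.2 Θ-strata

Let $\mathfrak X$ be a quasi-smooth derived stack whose truncation is the quotient of a quasi-projective scheme by a linear group. A closed *Θ-stratum* is a union $\mathfrak S$ of components of $\operatorname{Map}([\mathbb A^1/\mathbb G_m],\mathfrak X)$ on which evaluation at $1$ is a closed immersion. This condition depends only on the truncation. The *center* $\mathfrak Z\subset\operatorname{Map}(B\mathbb G_m,\mathfrak X)$ parametrizes the associated graded objects. The moving part of $T_{\mathfrak X}|_{\mathfrak Z}$ splits by the sign of the weight into a part $N^{\rm tan}$ tangent to $\mathfrak S$ and a normal part $N^{\rm nor}$.

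**Proposition 2.1** (Halpern-Leistner [H1, §5]; see also [H2, H3]). *For a perfect complex $G$, the local cohomology $R\Gamma_{\mathfrak S}(\mathfrak X,G)$ is a finite iterated extension of the complexes*
$$R\Gamma\bigl(\mathfrak Z,\ G\otimes\operatorname{Sym}^i(N^{\rm tan})^\vee\otimes\operatorname{Sym}^jN^{\rm nor}\otimes\varepsilon(N^{\rm nor})\bigr),\qquad i,j\geq0,$$
*almost all of which vanish for reasons of weight.*

The filtrations are canonical, so they are compatible with restriction to $U\times\mathfrak X$ for affine open $U\subset B$. Thus the proposition also holds for direct images on $B$. When $\mathfrak Z$ and $\mathfrak X\setminus\mathfrak S$ are complete, it shows that $\chi_B(\mathfrak X,G)$ is defined and computes $\chi_B(\mathfrak X,G)-\chi_B(\mathfrak X\setminus\mathfrak S,G)$. Several strata are removed one after another.

### 2.3 Reduced stacks

Put $W=\operatorname{Spec}\operatorname{Sym}(H^2(X,\mathcal O)^\vee[1])$. Its truncation is a point $0$. The exponential of the tautological element of $H^1(X\times W,\mathcal O)$ is a line bundle on $X\times W$. Tensoring with it gives a map $\mathcal Pic\times W\to\mathbb R\mathcal Pic$ to the derived Picard stack, compatible with the group laws. It is an isomorphism on truncations and on tangent complexes, hence an equivalence (compare [STV]).

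The determinant therefore gives a map $o:\mathfrak M(y)\to W$ with $o(E_1\oplus E_2)=o(E_1)+o(E_2)$. On obstruction spaces it induces the trace $\operatorname{Ext}^2(E,E)\to H^2(\mathcal O)$ [STV]. For a stack $\mathfrak Y$ over $\mathfrak M(y)$, let $\mathfrak Y^\circ$ be the derived fibre of $o$ over $0$. The trace is surjective since $r>0$. So $\mathfrak M(y)^\circ$ is quasi-smooth and $\mathfrak M^{ss}_H(y)^\circ$ is complete.

**Lemma 2.2.** *If the fibre $\mathfrak Y_0$ of a map $\mathfrak Y\to W$ is complete, then $\chi_B(\mathfrak Y,G)=0$ for every perfect $G$.*

**Proof.** The module $\mathcal O_W$ has a finite filtration with pieces $\Lambda^iH^2(\mathcal O)^\vee\otimes\mathcal O_0[i]$. Pulling it back gives
$$\chi_B(\mathfrak Y,G)=\sum_i(-1)^i\binom{p_g}{i}\chi_B(\mathfrak Y_0,G)=0.\qquad\blacksquare$$

### 2.4 Complexes with three terms

Let $\mathfrak U$ be a complete stack which is a $\mathbb G_m$-gerbe. Let $V_0\xrightarrow{a}V_1\xrightarrow{b}V_2$ be vector bundles of weight one, with a null-homotopy of $ba$. Let $V$ be the total complex, in degrees $0,1,2$, and put $V'=V^\vee[-2]$. Write $V^\times$ for the complement of the zero section in $\operatorname{Spec}\operatorname{Sym}V^\vee$, and define $V'^\times$ in the same way.

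**Proposition 2.3.** *Let $G$ be perfect on $B\times\mathfrak U$. If the two terms on the left are defined, then*
$$\chi_B(V^\times,G)-\chi_B(V'^\times,G\otimes\varepsilon(V))=\chi_B(\mathfrak U,G\otimes\langle V\rangle_\infty)-\chi_B(\mathfrak U,G\otimes\langle V\rangle_0).$$

**Proof.** Take the local cohomology of the structure sheaves of the two total spaces along their zero sections. Let $R$ and $R'$ be the direct images on $\mathfrak U$. We have triangles
$$R\to\operatorname{Sym}V^\vee\to\mathcal O_{V^\times},\qquad R'\to\operatorname{Sym}(V[2])\to\mathcal O_{V'^\times}.$$
Since $G$ has finitely many weights, it suffices to find, in each weight $w$, an isomorphism
$$R_w\simeq(R'\otimes\det V)_w[\operatorname{rk}V-2w].\tag{5}$$

Both sides commute with base change, so we may treat the universal case. There the $V_i$ are vector spaces of dimensions $v_i$, and the base is $[\operatorname{Spec}A/\prod GL(V_i)]$. The dg algebra $A$ is freely generated by the entries of $a$ and $b$ in degree $0$, and of a matrix $h$ in degree $-1$, with $dh=ba$.

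Let $x,\xi,u$ be coordinates on $V_0,V_1,V_2$, of degrees $0,-1,-2$. Let $x',\xi',u'$ be coordinates on $V_2^\vee,V_1^\vee,V_0^\vee$, of the same degrees. The two symmetric algebras are $A[x,\xi,u]$ and $A[x',\xi',u']$. Their differentials are $d_A+Q$ and $d_A+Q'$, where
$$Q=(ax)\cdot\partial_\xi+(b\xi-hx)\cdot\partial_u,\qquad Q'=(b^tx')\cdot\partial_{\xi'}+(a^t\xi'-h^tx')\cdot\partial_{u'}.$$
These are bounded above complexes of free modules over $\mathbb C[x]$ and $\mathbb C[x']$, respectively. So $R$ is obtained by replacing $\mathbb C[x]$ with $H_0^{v_0}(\mathbb C[x])[-v_0]$, and $R'$ by replacing $\mathbb C[x']$ with $H_0^{v_2}(\mathbb C[x'])[-v_2]$.

In characteristic zero there are equivariant isomorphisms
$$H^{v_0}_0(\mathbb C[x])\simeq\mathbb C[u']\otimes\det V_0,\qquad \Lambda[\xi]\simeq\Lambda[\xi']\otimes\det V_1^{-1},\qquad\mathbb C[u]\simeq H_0^{v_2}(\mathbb C[x'])\otimes\det V_2.$$
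They carry the operators $x,\ \xi,\ \partial_\xi,\ \partial_u$ to $\partial_{u'},\ \partial_{\xi'},\ \xi',\ x'$. Hence their tensor product carries $Q$ to $Q'$.

It remains to compare degrees. A monomial of degrees $j,l,k$ in $u',\xi,u$ has weight $w=v_0+j-l-k$. Its cohomological degree is $v_0-l-2k$ in $R$ and $v_2-v_1+l-2j$ in $R'$. The difference is $2w-\operatorname{rk}V$, which proves (5). ∎

## 3 $L$-Bradlow Pairs and Their Duals

### 3.1 Semistability

Over $\mathfrak M(y)$ put $V=V(E)$, so that $V'=R\mathrm{Hom}(E,L\otimes K)$ by Serre duality. Define
$$\mathfrak P(y)=V^\times=\{(E,\ 0\ne\phi:L\to E)\},\qquad\mathfrak Q(y)=V'^\times=\{(E,\ 0\ne\psi:E\to L\otimes K)\}.$$

Over a bounded family, $V$ has the form required in §2.4. Indeed, choose an exact sequence of vector bundles $0\to L^{-1}\to G_0\to G_1\to G_2\to0$ with $G_0,G_1$ sums of sufficiently ample line bundles. Then all three sheaves $E\otimes G_i$ have no higher cohomology, and we take $V_i=H^0(E\otimes G_i)$.

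Put $\kappa=1$ for $\mathfrak P$ and $\kappa=-1$ for $\mathfrak Q$. A subsheaf $E'\subset E$ is *marked* if it contains $\operatorname{im}\phi$, respectively if $\psi|_{E'}\neq0$. Put $\epsilon(E')=1$ if it is marked, and $\epsilon(E')=0$ otherwise. Let $h_E$ denote the Hilbert polynomial, and order polynomials by their values at large integers.

Let $\delta\ge0$ be a rational polynomial of degree at most one. A pair is *$\delta$-semistable* if
$$\frac{h_{E'}+\kappa\,\epsilon(E')\,\delta}{\operatorname{rk}E'}\le\frac{h_E+\kappa\delta}{r}\tag{6}$$
for all nonzero $E'\subset E$. Call $E'$ *tight* if equality holds. Denote the open substacks of semistable pairs by $\mathfrak P_\delta(y)$ and $\mathfrak Q_\delta(y)$. For $\delta=0$ they are the preimages of $\mathfrak M^{ss}_H(y)$. In rank one every pair is semistable.

Call $\delta$ *critical* if $\delta=0$, or if some $\delta$-semistable pair has a proper tight subsheaf. For non-critical $\delta$, the truncations of $\mathfrak P_\delta(y)$ and $\mathfrak Q_\delta(y)$ are projective schemes, by [Mo, §4.1] and [HL1, Theorem 0.1].

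**Lemma 3.1.** *Let $r\ge2$. There are finitely many critical values. The semistable locus is constant between consecutive ones, and empty beyond the last one.*

**Proof.** Apply (6) to $\operatorname{im}\phi$ or $\ker\psi$. This bounds the linear coefficient of any $\delta$ for which a semistable pair exists. Then (6) bounds $\mu_{\max}(E)$, so the sheaves occurring for some $\delta$ form a bounded family. In this range of $\delta$, a saturated subsheaf which is tight or violates (6) has slope bounded below. By Grothendieck's lemma, such subsheaves have finitely many Hilbert polynomials. So semistability is governed by finitely many linear inequalities in $\delta$. ∎

For critical $\delta$, let $\delta_\pm$ be obtained by adding or subtracting a sufficiently small positive constant.

### 3.2 Obstruction theory

**Lemma 3.2.** *The stacks $\mathfrak P(y)$ and $\mathfrak Q(y)$ are quasi-smooth. If $r\ge2$, so are $\mathfrak P(y)^\circ$ and $\mathfrak Q(y)^\circ$.*

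**Proof.** We must show that $H^2$ of the tangent complex vanishes. For $\mathfrak P(y)$ this group is the cokernel of $\operatorname{Ext}^2(E,E)\to\operatorname{Ext}^2(L,E)$. The dual map is
$$\operatorname{Hom}(E,L\otimes K)\to\operatorname{Hom}(E,E\otimes K),\qquad\psi\mapsto\phi\psi.$$
For $\mathfrak Q(y)$ the dual map is $\phi\mapsto\phi\psi$. In the reduced case the target is divided by $H^0(K)\cdot\mathrm{id}$. If $\phi$ and $\psi$ are both nonzero, then $\phi\psi$ has generic rank one. So it is nonzero, and it is not scalar if $r\ge2$. ∎

### 3.3 The strata at a critical value

**Lemma 3.3.** *Let $r\geq2$ and let $\delta$ be critical. Let $\delta'$ be $\delta_+$ or, if $\delta>0$, $\delta_-$. The complement of $\mathfrak P_{\delta'}(y)^\circ$ in $\mathfrak P_\delta(y)^\circ$ is a finite union of Θ-strata, each closed in the complement of the preceding ones. They are indexed by decompositions $y=y_1+y_2$ into types of positive rank with*
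$$(h_{y_1}+\kappa\delta)/\operatorname{rk}y_1=P_{y_2}.$$
*The center is the fibre of $o(E_1)+o(E_2)$ on $\mathfrak P_{\delta'}(y_1)\times\mathfrak M^{ss}_H(y_2)$. On the stratum, $E_1$ is a subsheaf if $\kappa(\delta'-\delta)>0$, and a quotient otherwise. The same holds for $\mathfrak Q$.*

**Proof.** Suppose that $\kappa(\delta'-\delta)>0$. A $\delta$-semistable pair is $\delta'$-unstable exactly when it has a proper tight marked subsheaf. From (6) and the identity $h_{E'\cap E''}+h_{E'+E''}=h_{E'}+h_{E''}$, tight marked subsheaves are closed under intersection. So there is a smallest one, $E_1$. It is $\delta'$-stable, and $E_2=E/E_1$ is semistable. Conversely, every extension of this kind is $\delta$-semistable.

Remove these loci in increasing order of $\operatorname{rk}E_1$. At each stage, the relative Quot scheme of marked subsheaves of type $y_1$ is proper over the remaining open substack. (For $\mathfrak Q$ we have $\delta>0$ here, so (6) forces every subsheaf of type $y_1$ to be marked.) It is injective on points, by minimality. A nonzero relative tangent vector would be a map $E_1\to E_2$ whose kernel is a smaller tight marked subsheaf. So the morphism is a closed immersion. Its source is the stack of two-step filtrations of the given type, so it is a Θ-stratum.

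If $\kappa(\delta'-\delta)<0$, use tight unmarked subsheaves, which are closed under sums. Take the largest one, $E_2$, and remove the loci in decreasing order of its rank. A nonzero relative tangent vector is now a map $E_2\to E/E_2$ whose image would enlarge $E_2$.

A graded pair is a direct sum $E_1\oplus E_2$ with $\phi$ or $\psi$ on $E_1$. Since $\operatorname{Map}(B\mathbb G_m,W)=W$, the derived center is as stated. ∎

### 3.4 Rank one case

Let $y_1$ be the type of $I_Z\otimes\mathcal L\otimes L$, where $c_1(\mathcal L)=a$ and $Z$ has length $n$. The tensor product map $\mathbb R\mathcal Pic^a\times X^{[n]}\to\mathfrak M(y_1)$ is an isomorphism on truncations and tangent complexes, hence an equivalence.

Let $\operatorname{Div}_a$ be the derived Hilbert scheme of divisors of class $a$, that is, $\mathfrak P(y_1)$ for $n=0$. Its virtual dimension is $a(a-K)/2$. Let $\mathcal B$ be the set of classes $a$ for which $a$ and $K-a$ are both effective. It is finite, since $0\le aH\le KH$.

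As in [DKO], we have $a(a-K)\le0$ for $a\in\mathcal B$. To see this, let $a_0,K_0$ be the images of $a,K$ on the minimal model. Then $a(a-K)=a_0(a_0-K_0)-\sum j_i(j_i-1)$ for some integers $j_i$. Since $K_0$ is nef, $0\le a_0K_0\le K_0^2$. The Hodge index theorem gives $a_0^2\le a_0K_0$ if $K_0\not\equiv0$, and $a_0=0$ otherwise.

On a projective scheme, the virtual structure sheaf lies in the part of $G_0$ generated by sheaves of dimension at most the virtual dimension. Indeed, it is the Gysin image of the structure sheaf of a cone in a vector bundle [CFK], and pull-back to a vector bundle is surjective on integral Chow groups. Thus for $a\in\mathcal B$ we can fix expressions
$$[\mathcal O_{\operatorname{Div}_a}]=\sum_Dm_D[\mathcal O_{\{D\}}],\qquad m_D\in\mathbb Z,$$
taking the empty sum when $a(a-K)<0$. These are the data used in §1.3.

**Lemma 3.4.** *Let $\mathfrak Y$ be complete, and let $G$ be perfect on $B\times\mathfrak M(y_1)\times\mathfrak Y$. Then*
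$$\chi_B(\mathfrak P(y_1)\times\mathfrak Y,G)=\chi_B\bigl(\mathfrak Q(y_1)\times\mathfrak Y,G\otimes\varepsilon(V(E_1))\bigr)=\sum_{[D]=a}m_D\,\chi_B\bigl(X^{[n]}\times\mathfrak Y,\ G(\mathcal I\otimes L(D))\,e(\Xi_D)\bigr).$$

**Proof.** Apply Proposition 2.3 on the unreduced stack $\mathfrak M(y_1)\times\mathfrak Y$. Its right side vanishes by Lemma 2.2, which gives the first equality.

If $a\notin\mathcal B$, then $\mathfrak P(y_1)$ or $\mathfrak Q(y_1)$ is empty, so all terms vanish. Let $a\in\mathcal B$. The triangle $R\Gamma(I_Z\otimes\mathcal L)\to R\Gamma(\mathcal L)\to\mathcal L^{[n]}$ exhibits $\mathfrak P(y_1)$ as the derived zero locus of a section of the tautological bundle on $\operatorname{Div}_a\times X^{[n]}$. Its Koszul complex and the expression for $[\mathcal O_{\operatorname{Div}_a}]$ give the last term. ∎

## 4 Transition Formula

### 4.1 The transition at a critical value

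Let $r\ge2$, and let $F$ be perfect on $B\times\mathfrak M(y)$. For $y=y_1+y_2$ with $\operatorname{rk}y_1=1$, and for $*\in\{0,\infty\}$, put
$$C_*(y_1)=\chi_B\bigl(\mathfrak P(y_1)\times\mathfrak M^{ss}_H(y_2)^\circ,\ F(E_1\oplus E_2)\otimes\langle N(E_1,E_2)\rangle_*\bigr).$$
Weights refer to the scalars of $E_2$.

**Proposition 4.1.** *Let $\delta\geq0$ be critical, and put $F'=F\otimes\varepsilon(V)$. Then*
$$\chi_B(\mathfrak P_\delta^\circ,F)-\chi_B(\mathfrak P^\circ_{\delta_+},F)=\sum_{P_{y_2}-P_{y_1}=\delta}C_0(y_1),$$
$$\chi_B(\mathfrak Q_\delta^\circ,F')-\chi_B(\mathfrak Q^\circ_{\delta_+},F')=\sum_{P_{y_1}-P_{y_2}=\delta}C_\infty(y_1).$$
*If $\delta>0$, the same formulas hold for $\delta_-$ with $C_0$ and $C_\infty$ exchanged. In particular, all these indices are defined.*

**Proof.** Apply Proposition 2.1 to the strata of Lemma 3.3. The centers are complete. Write $o_i=o(E_i)$.

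*Step 1: $\operatorname{rk}y_1\ge2$.* The fibre of $o_1$ on the center is $\mathfrak P_{\delta'}(y_1)^\circ\times\mathfrak M^{ss}_H(y_2)^\circ$, or its analogue for $\mathfrak Q$. It is complete by Lemma 3.2. So the stratum contributes zero, by Lemma 2.2.

*Step 2: $\operatorname{rk}y_1=1$, for $\mathfrak P$.* Consider the fibre of $to_1+o_2$ on $\mathbb A^1\times\mathfrak P(y_1)\times\mathfrak M^{ss}_H(y_2)$. It is quasi-smooth over $\mathbb A^1$, because $o_2$ is a quasi-smooth morphism, and its truncation is a constant family. Since $K_0(B\times\mathbb A^1)=K_0(B)$, we may replace the center ($t=1$) by $\mathfrak P(y_1)\times\mathfrak M^{ss}_H(y_2)^\circ$ ($t=0$).

The moving part of the tangent complex has pieces $N(E_1,E_2)$. If $E_1$ is the subsheaf, the directions tangent to the stratum are those of negative weight, and Proposition 2.1 gives $\langle N\rangle_0$. If $E_1$ is the quotient, it gives $\langle N\rangle_\infty$. This proves the formulas for $\mathfrak P$.

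*Step 3: $\operatorname{rk}y_1=1$, for $\mathfrak Q$.* Step 2 applies with $V(E_2)$ replaced by $V(E_2)'$ in $N$. Since $\kappa=-1$, the two expansions change places. Now $\varepsilon(V)=\varepsilon(V(E_1))\otimes\varepsilon(V(E_2))$, and in $K$-theory
$$\varepsilon(V(E_2))\otimes\langle V(E_2)'\rangle_*=\langle V(E_2)\rangle_*.$$
The remaining factor $\varepsilon(V(E_1))$ converts $\mathfrak Q(y_1)$ into $\mathfrak P(y_1)$, by Lemma 3.4. So the contribution is again $C_*(y_1)$. ∎

### 4.2 Proof of Theorem 1.1

Add the formulas of Proposition 4.1 over all critical values, and use Lemma 3.1:
$$\chi_B(\mathfrak P_0^\circ,F)=\sum_{P_{y_1}\le P_{y_2}}C_0(y_1)-\sum_{P_{y_1}<P_{y_2}}C_\infty(y_1),$$
$$\chi_B(\mathfrak Q_0^\circ,F')=\sum_{P_{y_1}\ge P_{y_2}}C_\infty(y_1)-\sum_{P_{y_1}>P_{y_2}}C_0(y_1).$$
A decomposition which gives no critical value has empty center and contributes zero.

The difference of the right sides is $\sum(C_0(y_1)-C_\infty(y_1))$, taken over *all* $y_1$ of rank one. By Lemma 3.4, this is the right side of (1). It is a finite sum, since $\mathfrak M_H^{ss}(y_2)$ is empty for $n\gg0$ by Bogomolov's inequality. By Proposition 2.3 on $\mathfrak M^{ss}_H(y)^\circ$, the difference of the left sides is the left side of (1). ∎

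### 4.3 Proof of Theorem 1.2

We may assume that $F$ has weight zero. Suppose that $\chi(L,y)>0$. The weight zero part of $\langle V\rangle_\infty=\operatorname{Sym}V^\vee$ is $\mathcal O$, while all weights of $\langle V\rangle_0$ are at least $\chi(L,y)$. So the left side of (1) is $\operatorname{Ind}_H(y;F)$. Each term on the right is the direct image on $B$ of an index in rank $r-1$, of a class of weight zero, with parameter variety $B\times X^{[n]}$.

In rank one the index does not involve $H$. Choosing any $L$ with $\chi(L,y)>0$, we obtain the first claim by induction on $r$.

Now assume (2). We have $\chi(\mathcal O_X)\ge0$ because $p_g>0$, so $\chi(L,y)>0$. In each term of (1),
$$\chi(L,y_2)=\chi(L,y)-\chi(\mathcal O_X)+n>(r-3)\chi(\mathcal O_X).$$
So (2) is inherited, and we can apply (1) repeatedly with the same $L$. We end on the reduced stack in rank one, which is $B\mathbb G_m\times\operatorname{Pic}^a\times X^{[n_r]}$. Since $N$ is additive in its second argument, the result is (3). ∎

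## 5 Invariants

### 5.1 Proof of Theorem 1.3

Take $L=\mathcal O(-m)$ with $m\gg0$. Then $V$ is a vector bundle of rank $\chi=\chi(L,y)$ on $\mathfrak M^{ss}_H(y)$. Put $P=\mathfrak P_{0_+}(y)^\circ$ and $T_{\rm rel}=V/\mathcal O\phi$. Mochizuki's integral [Mo, §7.3] of a class $\Phi$ is
$$\int_{\mathcal M^{ss}(\hat y)}\Phi=\frac1{r\chi}\,p_{B*}\bigl(\Phi\cdot\operatorname{Eu}(T_{\rm rel})\cap[B]\times[P]^{\rm vir}\bigr).\tag{7}$$
Indeed, his stack of oriented reduced pairs is a $\mu_r$-gerbe over the truncation of $P$, with universal sheaf $\hat E$. His obstruction theory descends, and has virtual tangent class $V+\mathbb T+\mathcal O^{p_g}$, as does that of $P$. The virtual classes agree because they depend only on the scheme and this $K$-class [S].

For $r=1$, the theorem is Grothendieck–Riemann–Roch on $\operatorname{Pic}^a\times X^{[n]}$. Let $r\ge2$, and put
$$G=\sum_{j=0}^{\chi-1}(-1)^j(\chi-j)\Lambda^jV^\vee.$$
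On $P$ this class equals $e(T_{\rm rel})$. Its weights lie in $[1-\chi,0]$, and its weight zero part is $\chi\cdot\mathcal O$. Since $\mathfrak Q_0(y)$ is empty, Proposition 2.3 gives
$$\chi_B(\mathfrak P_0^\circ,F\otimes G)=\chi\cdot\operatorname{Ind}_H(y;F).$$

If $y_1$ has rank one and $P_{y_1}=P_y$, then $\mathfrak Q(y_1)$ is empty for reasons of slope. Lemma 3.4 and Proposition 4.1 at $\delta=0$ therefore give
$$\chi\cdot\operatorname{Ind}_H(y;F)=\chi_B\bigl(P,F\otimes e(T_{\rm rel})\bigr).$$
Apply the virtual Riemann–Roch theorem [FG, CFK] on the projective scheme $P$. The Chern character of the right side is
$$p_{B*}\bigl(\operatorname{ch}(F)\operatorname{td}(\mathbb T)\operatorname{Eu}(T_{\rm rel})\cap[B]\times[P]^{\rm vir}\bigr).$$
Comparing with (7) finishes the proof. ∎

### 5.2 Proof of Theorem 1.4

Call a complex *tautological* if it is a direct image along $X^k$ of a tensor product of Schur functors of the $E^{(i)}$, a power of $\det(E|_{x_0})$, and a perfect complex on $B\times\operatorname{Pic}^{c_1(y)}\times X^k$. By Grothendieck–Riemann–Roch, its Chern character is a series of descendents.

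**Lemma 5.1.** *Modulo descendents of arbitrarily large codimension, every descendent $\Phi(E)$ is a rational combination of Chern characters of tautological complexes. For $\Phi(\hat E)$, complexes of weight zero suffice.*

**Proof.** The Adams operation $\psi^jE$ is an alternating sum of Schur functors, and
$$\operatorname{ch}\psi^jE=\sum_lj^l\operatorname{ch}_l(E),\qquad\operatorname{ch}\bigl(\psi^{jr}E\otimes\det(E|_{x_0})^{-j}\bigr)=\sum_l(jr)^l\operatorname{ch}_l(\hat E).$$
Inverting a Vandermonde matrix isolates each $\operatorname{ch}_l$ up to terms of arbitrarily high order. The coefficient $\gamma/\operatorname{td}(X^k)$ is a rational combination of Chern characters. ∎

The integral (7) vanishes on classes of codimension greater than $d+\dim B$, and $\operatorname{td}(\mathbb T)$ is invertible. By Lemma 5.1 and Theorem 1.3, $\int\Phi(\hat E)$ is therefore a combination of classes $\operatorname{ch}\operatorname{Ind}_H(y;F)$, where the complexes $F$ and the coefficients do not depend on $H$ or $m$. The first claim follows from Theorem 1.2.

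Next take the Chern character of (1) for a tautological $F$. Apply Theorem 1.3 on the left, and on the right with parameter variety $B\times X^{[n]}$. A class of weight zero is unchanged when the universal sheaf is normalized, so we may write $\hat E$ and $\hat E_2$.

Both $V$ and $N$ have weights $\pm1$. Hence, in each codimension, the Chern characters of the two fractions in (1) are rational functions of $z$ with poles only at $0,1,\infty$. By the residue theorem, $\operatorname{Res}_z$ becomes the residue at $s=0$, where $z=e^s$. There $\operatorname{ch}(1/e(N))=\operatorname{td}(N)/\operatorname{Eu}(N)$.

Modulo trivial bundles, we have
$$(\mathbb T+V)(E_1\oplus E_2)=T_{X^{[n]}}-\Xi_D+\mathbb T(E_2)+N(E_1,E_2).$$
So, with $\Psi=\operatorname{ch}(F)\operatorname{td}(\mathbb T+V)$, we obtain
$$r\int_{\mathcal M^{ss}(\hat y)}\operatorname{Res}_s\frac{\Psi(\hat Ee^s)}{\operatorname{Eu}(V(\hat Ee^s))}=-(r-1)\sum_{D,n}m_D\int_{X^{[n]}}\int_{\mathcal M^{ss}(\hat y_2)}\operatorname{Res}_s\frac{\Psi(E_1\oplus\hat E_2e^s)\operatorname{Eu}(\Xi_D)}{\operatorname{Eu}(N(E_1,\hat E_2e^s))}.\tag{8}$$
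Both sides are linear in $\Psi$ and vanish when $\Psi$ has large codimension. By Lemma 5.1, (8) holds for every descendent $\Psi$.

Let $\chi=\chi(L,y)>0$, and take $\Psi(E)=\Phi(\hat E)\,\omega^{\chi-1}$. The left side of (8) becomes $r\int\Phi(\hat E)$. For $E=E_1\oplus\hat E_2e^s$ we have
$$\omega=\frac{(r-1)s}{r}=:t,\qquad\hat E=E_1e^{-t}\oplus\hat E_2e^{t/(r-1)},\qquad(r-1)\operatorname{Res}_s=r\operatorname{Res}_t.$$
Therefore
$$\int_{\mathcal M^{ss}(\hat y)}\Phi(\hat E)=-\sum_{D,n}m_D\int_{X^{[n]}}\int_{\mathcal M^{ss}(\hat y_2)}\operatorname{Res}_t\frac{\Phi(E_1e^{-t}\oplus\hat E_2e^{t/(r-1)})\,t^{\chi-1}\operatorname{Eu}(\Xi_D)}{\operatorname{Eu}(N(E_1,\hat E_2e^{rt/(r-1)}))}.$$
The residue is a descendent of $\hat E_2$ over $B\times X^{[n]}$. Condition (2) is inherited as in §4.3, and iteration gives (4). ∎

### 5.3 Proof of Corollary 1.5

The class $\gamma^k(F_i-\operatorname{rk}F_i)$ is an integral combination of exterior powers of $F_i$. Its Chern character is $c_k(F_i)$ plus terms of higher codimension. Apply Theorem 1.3, with $B$ a point, to $F=\prod\gamma^{k_i}(F_i-\operatorname{rk}F_i)$. This gives $r\int\prod c_{k_i}(F_i)=\operatorname{Ind}_H(y;F)\in\mathbb Z$.

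For the second claim, a quasi-smooth stack whose truncation has the virtual dimension is classical. A line bundle on a good moduli space has the same cohomology as its pull-back to the stack. ∎

### 5.4 Proof of Corollary 1.6

We first recall the induction of [EGL], which is valid in Chow groups. It shows that any polynomial in the classes $\operatorname{ch}_l(\mathcal I^{(i)})$ on $X^{[n]}\times X^k$, with coefficients in $R^*(X^k)$, pushes forward into $R^*(X^k)$.

Pull the polynomial back along the generically finite map $X^{[n-1,n]}\to X^{[n]}$. The nested Hilbert scheme is $\mathbb P(\mathcal I_{n-1})$ over $X^{[n-1]}\times X$, and on it $\mathcal I_n=\mathcal I_{n-1}-\mathcal O(1)\otimes\mathcal O_\Delta$ in $K$-theory. The class $c_1(\mathcal O(1))^j$ pushes forward to $(-1)^jc_j(-\mathcal I_{n-1})$. Since $\operatorname{ch}\mathcal O_\Delta\in R^*(X^2)$, we get a polynomial of the same kind on $X^{[n-1]}\times X^{k+1}$. The rings $R^*$ are preserved by push-forward along projections, which completes the induction.

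This already proves the corollary for $r=1$. For $r\ge2$, use (4) with $B=X^k$ and any $L$ satisfying (2). The factor $\det^*[\mathcal L]$ reduces the integral over $\operatorname{Pic}^a$ to evaluation at a point. Each $E_i$ is then a universal ideal sheaf twisted by a fixed line bundle. By Grothendieck–Riemann–Roch, the integrand is the push-forward, along further copies of $X$, of a polynomial in their Chern characters with coefficients in $R^*$. Apply the preceding paragraph to the $r$ Hilbert schemes in turn. ∎
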